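\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\newcommand{\newsection}{\par\medskip\noindent\refstepcounter{subsection}{\large\bf\thesubsection}\quad}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1:}\ \itshape}{\par\medskip}
\newcommand{\Proof}{\par\noindent\underline{Proof:}\quad}
\newcommand{\QED}{\hfill$\Box$\par\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\B}{\mathcal B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fb}{\mathfrak b}
\newcommand{\tK}{\tilde K}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\OAff}{\operatorname{OAff}(\R^3)}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

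\begin{document}

\begin{center}
{\LARGE Complete constant mean curvature surfaces with\\[1mm] prescribed conformal structure and symmetries}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\section{Introduction}

This paper concerns the existence of conformal immersions $\Psi:\D\to\R^3$ of constant mean curvature (CMC-immersions) whose symmetries are given in advance. Here $\D$ is the unit disk or the complex plane. The mean curvature is always $1$; other nonzero values follow by scaling. Let $\OAff$ be the group of proper Euclidean motions. Following Dorfmeister and Haak \cite{DH1}, we attach to $\Psi$ the groups
$$\Aut\Psi(\D)=\{T\in\OAff\mid T\Psi(\D)=\Psi(\D)\},$$
$$\Aut_\Psi\D=\{g\in\Aut\D\mid \Psi\circ g=T\circ\Psi\ \mbox{for some }T\in\OAff\},$$
and the homomorphism $\psi:g\mapsto T$ from the second to the first.

Let $\Gamma\subset\Aut\D$ act properly discontinuously, and let $\rho:\Gamma\to\OAff$ be a homomorphism. We call $\Psi$ \emph{equivariant} if $\Psi\circ g=\rho(g)\circ\Psi$ for all $g\in\Gamma$. Theorem 4.2 of \cite{DH1}, and the recipe based on it in Sections 4.3 and 4.4 there, give necessary and sufficient conditions on the meromorphic potential of $\Psi$ for $\Gamma\subset\Aut_\Psi\D$. One of them is the invariance of the Hopf differential. The others involve loop group splittings of the unknown frame, and it is left open when they can be met. We show that, if $\Gamma\backslash\D$ is noncompact, the only obstruction is the following evident one.
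\begin{description}
\item[(R)] If $g\in\Gamma$ fixes a point $p$ and $g'(p)=e^{i\phi}\neq1$, then $\rho(g)$ is a rotation about a line through the angle $\pm\phi$.
\end{description}
More precisely, Theorem~\ref{main} states that under (R)
\begin{itemize}
\item every nonzero $\Gamma$-invariant holomorphic quadratic differential is the Hopf differential of an equivariant CMC-immersion, and
\item there are \emph{complete} CMC-immersions with $\Aut_\Psi\D=\Gamma$, $\psi=\rho$ and $\Aut\Psi(\D)=\rho(\Gamma)$, and their Hopf differentials are dense among the invariant ones.
\end{itemize}
In particular, every open Riemann surface is the conformal structure of a complete CMC-surface in $\R^3$, and every countable group of proper motions is the full group $\Aut\Psi(\D)$ of a complete CMC-surface.

Many noncompact CMC-surfaces with topology or symmetry have been found by gluing \cite{Ka}, by conjugate constructions \cite{GB}, and by loop group methods \cite{DH2,KKRS,Sc,Tr}. In these works the conformal structure is special or is determined by the construction. Results for arbitrary conformal structure are known for surfaces with a finite dimensional Weierstra\ss\ representation. For minimal surfaces they are due to Alarc\'on and L\'opez \cite{AL}, and for mean curvature one in hyperbolic space to Alarc\'on, Castro-Infantes and Hidalgo \cite{ACH}. Closest to our theorem is the work on equivariant minimal surfaces by Forstneri\v c \cite{Fc} and by Alarc\'on and Forstneri\v c \cite{AF3}, where the counterpart of (R) appears. We know of no such result for nonzero mean curvature in $\R^3$. There the closing conditions are equations in a loop group, and no coordinate function can be held fixed while the surface is deformed.

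In Chapter~\ref{ch2} we put the DPW construction \cite{DPW} into a form in which the invariant potentials are an affine space. In Chapter~\ref{ch3} we solve the closing conditions without changing the Hopf differential. Chapter~\ref{ch4} begins with a deformation which attaches spherical caps along the boundary of a surface, and ends with the main theorem. Chapter~\ref{ch5} contains the applications. Among them are complete CMC-immersions of any bordered Riemann surface into any ball. Section~\ref{limits} lists what we do not prove; notably, we do not obtain completeness and an exactly prescribed Hopf differential at the same time.

Several ideas are borrowed. Section~\ref{period} is an infinite dimensional version of the period dominating sprays of \cite{AF1}; the implicit function theorem was applied to DPW monodromy problems by Traizet \cite{Tr}. Section~\ref{steer} uses the rapid oscillations of convex integration. Section~\ref{caps} adapts the Riemann--Hilbert method of \cite{AF2,ADFL}, and the radius estimate in Section~\ref{bordered} goes back to Nadirashvili \cite{Na}.

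\section{Invariant potentials in the DPW approach}\label{ch2}

\newsection\label{loops}
We identify $\R^3$ with $\mathbf{su}(2)$, so that $|X|^2=-2\operatorname{tr}X^2$ and the cross product is the bracket. Put
$$\sigma_+=\mat0100,\quad\sigma_-=\mat0010,\quad\sigma_3=\mat100{-1},\quad\nu_0=\tfrac i2\sigma_3,\quad e_1=\binom10 .$$
Let $\Lambda$ be the group of $H^2$-loops in $\mathbf{SL}(2,\C)$, with loop parameter $\lambda=e^{i\theta}$. Let $\U$ be the subgroup of unitary loops and $\Lambda^+$ the subgroup of loops which extend holomorphically to $|\lambda|<1$. For such a loop $b$, we write $b_0$ for its value at $\lambda=0$. Let $\B=\{b\in\Lambda^+\mid b_0\mbox{ upper triangular}\}$. The Lie algebras of $\Lambda,\U,\B$ are the Hilbert spaces $\fg,\fu,\fb$.

We use the Iwasawa decomposition \cite{PS,DPW}, in the untwisted form of \cite[Section 3.3]{DH1}: every $\Phi\in\Lambda$ is uniquely a product $\Phi=Fb$, where $F\in\U$, $b\in\B$ and $b_0$ has positive diagonal, and the factors depend smoothly on $\Phi$. Correspondingly $\fg=\fu\oplus\fb_+$, where $\fb=\fb_+\oplus\R\nu_0$.

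Sym's formula defines a surjective submersive homomorphism
$$\tau:\U\to\OAff,\qquad\tau(F)X=\Ad(F(1))X-(\partial_\theta F\cdot F^{-1})(1).$$
Its kernel $\U_0$ contains $-I$, and the Lie algebra $\fu_0$ of $\U_0$ has codimension $6$ in $\fu$. For $\Phi=Fb$ and $x\in\C^2$ we set $P(\Phi)=\tau(F)0\in\R^3$ and $\|x\|_\Phi=|b_0x|$. Then
\begin{equation}\label{trafo}
P(\chi\Phi p)=\tau(\chi)P(\Phi),\qquad\|x\|_{\chi\Phi p}=\|p_0x\|_\Phi\qquad(\chi\in\U,\ p\in\Lambda^+).
\end{equation}
Finally, let
$$N(x)=\mat{-x_1x_2}{x_1^2}{-x_2^2}{x_1x_2}.$$
We have $N(x)^2=0$, $N(e_1)=\sigma_+$, and $N(Tx)=TN(x)T^{-1}$ if $\det T=1$. The Hopf map $n:S^3\to S^2$ is given by $n(Ue_1)=\Ad(U)\nu_0$, $U\in\mathbf{SU}(2)$.

\begin{stmt}{Lemma}
Let $|x|=1$, $\zeta\in\C$ and $G=I+\lambda^{-1}\zeta N(x)$. Then
$$\|x\|_G^2=\frac1{1+|\zeta|^2},\qquad|P(G)-n(x)|=1,\qquad|P(G)|=\frac{2|\zeta|}{\sqrt{1+|\zeta|^2}}.$$
\end{stmt}
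\Proof By \eqref{trafo} we may take $x=e_1$. With $r^2=1+|\zeta|^2$ the Iwasawa factors are
$$F=\frac1r\mat1{\lambda^{-1}\zeta}{-\lambda\bar\zeta}1,\qquad b=\frac1r\mat10{\lambda\bar\zeta}{r^2},$$
and $P(G)=\nu_0-\Ad(F(1))\nu_0$.\QED

\newsection\label{frames}
A \emph{frame} is a holomorphic map $\Phi$ from a connected open subset of $\D$ to $\Lambda$. Its \emph{potential} is $\xi=\Phi^{-1}\Phi'$. Both are called \emph{normal} if, for some holomorphic function $E$,
$$\xi\equiv\lambda^{-1}\sigma_+-\tfrac12E\sigma_-\pmod\fb.$$
For $b\in\B$ and $\beta=(b_0)_{11}$, matrix multiplication gives
\begin{equation}\label{conj}
b^{-1}(\lambda^{-1}a\sigma_++d\sigma_-)b\equiv\lambda^{-1}\beta^{-2}a\sigma_++\beta^2d\sigma_-\pmod\fb.
\end{equation}
In our normalization the DPW construction reads as follows.

\begin{stmt}{Lemma}
If $\Phi=Fb$ is a normal frame, then $\Psi=P\circ\Phi$ is a CMC-immersion with Gau\ss\ map $\nu=\Ad(F(1))\nu_0$, line element $2\|e_1\|_\Phi^2|dz|$ and Hopf differential $\langle\Psi_{zz},\nu\rangle dz^2=E\,dz^2$.
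\end{stmt}
\Proof We have $F^{-1}F_{\bar z}=-b_{\bar z}b^{-1}\in\fb$ and $F^{-1}F_z=b\xi b^{-1}-b_zb^{-1}$. By \eqref{conj} and unitarity,
$$F^{-1}dF=(\lambda^{-1}\beta^2\sigma_++W)\,dz-(\lambda\beta^2\sigma_-+W^*)\,d\bar z,$$
where $W$ is independent of $\lambda$ and $W_{21}=-\frac12\beta^{-2}E$. Hence $\Psi_z=i\beta^2\Ad(F(1))\sigma_+$. This gives conformality, the normal and the line element. Differentiating once more gives $\langle\Psi_{zz},\nu\rangle=-2\beta^2W_{21}=E$. The $\lambda^{-1}$-part of the Maurer--Cartan equation gives $\Delta\Psi=2\Psi_x\times\Psi_y$.\QED

We call $\Phi$ \emph{nondegenerate} if the infinitesimal rotations about the normal lines of $\Psi$ span the Lie algebra of $\OAff$. Since $\Psi$ is real analytic, this can be tested at six points of any open subset, and it persists under small perturbations there. Note also that locally uniform convergence of frames implies locally smooth convergence of the immersions.

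\newsection\label{weights}
Until the end of Chapter~\ref{ch4} we fix $\Gamma$ and $\rho$ such that $M=\Gamma\backslash\D$ is noncompact and (R) holds. Let $\pi:\D\to M$ be the projection. The images of the fixed points of nontrivial elements are the \emph{cone points}; they form a closed discrete set. We identify functions on $M$ with their lifts.

Besides the theorems of Weierstra\ss\ and Mittag-Leffler on $M$ \cite{Fo}, we use the Runge--Mergelyan theorem \cite{Bi}: \emph{if $C\subset M$ is compact and $M\setminus C$ has no relatively compact component, then every continuous function on $C$ which is holomorphic in the interior is a uniform limit of functions holomorphic on $M$. Relatively compact components may be allowed if one admits a pole at a chosen point in each of them.} By truncating Fourier series in $\lambda$, the theorem extends to maps into $\fb$ and similar loop spaces.

A function $u$ has \emph{weight} $j$ if $(u\circ g)(g')^j=u$ for all $g\in\Gamma$. Let $w\,dz$ be the pull-back of a holomorphic one-form on $M$ without zeros. Then $w$ has weight $1$. It vanishes only at the fixed points, to order $m-1$ if the stabilizer has order $m$. Multiplying $w^j$ by a meromorphic function on $M$ with a suitable divisor, we obtain a holomorphic function $\omega_j$ of weight $j$, nonzero off the fixed points, with the following property. The holomorphic functions of weight $j$ over an open subset of $M$ are exactly the products of $\omega_j$ with holomorphic functions on that subset.

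Put $k_g=\diag\big((g')^{-1/2},(g')^{1/2}\big)$; this is defined up to sign. A potential is \emph{invariant} if
$$(\xi\circ g)g'=k_g^{-1}\xi k_g+k_g^{-1}k_g'\qquad(g\in\Gamma).$$
Differences of invariant potentials are the functions
$$\Omega(\varphi)=\mat{\varphi_{11}\omega_1}{\varphi_{12}}{\varphi_{21}\omega_2}{-\varphi_{11}\omega_1},$$
where $\varphi$ is a $\fg$-valued function on $M$. Off the fixed points, $\Omega$ is an automorphism of $\fb$. A \emph{spinor} is a pair $v=(v_1,v_2)^\top$ of functions of weights $0$ and $1$; equivalently, $v\circ g=(g')^{-1/2}k_g^{-1}v$. If $v$ is a spinor, then $N(v)$ has the form $\Omega(\varphi)$.

Subtract from $w'\,dz/2w$ the pull-back of a meromorphic one-form on $M$ whose only poles are simple poles of residue $(m-1)/2m$ at the cone points. The result is a holomorphic form $\gamma\,dz$ with $(\gamma\circ g)g'=\gamma-g''/2g'$. Hence the invariant normal potentials are exactly
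\begin{equation}\label{normal}
\xi=\lambda^{-1}\sigma_+-\tfrac12E\sigma_-+\gamma\sigma_3+\Omega(\varphi),
\end{equation}
where $E$ has weight $2$ and $\varphi$ is holomorphic with values in $\fb$.

\newsection\label{closed}
Fix $z_0\in\D$ with trivial stabilizer. A \emph{domain} is a compact connected subsurface $K\subset M$ such that $\pi(z_0)\in\Int K$, the boundary $\partial K$ is real analytic and free of cone points, and $M\setminus K$ has no relatively compact component. Let $\tK$ be the component of $\pi^{-1}(K)$ containing $z_0$, and let $\Gamma_K$ be its stabilizer. The set $\tK$ is simply connected, since a hole in it would produce a relatively compact component of $M\setminus K$.

A \emph{frame over $K$} is a frame on a neighbourhood of $\tK$ whose potential is invariant and holomorphic over a neighbourhood of $K$. It is \emph{global} if the potential, and hence the frame, is holomorphic on $\D$. For a frame over $K$ we have
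$$\Phi\circ g=\chi_g\Phi k_g\qquad(g\in\Gamma_K)$$
with constants $\chi_g\in\Lambda$, defined and multiplicative up to sign. We call $\Phi$ \emph{closed over $K$} if $\chi_g\in\U$ and $\tau(\chi_g)=\rho(g)$ for all $g\in\Gamma_K$. By \eqref{trafo}, $P\circ\Phi$ is then equivariant under $\Gamma_K$.

Every domain has an \emph{arc system}. By this we mean smooth arcs $c_1,\dots,c_n$ in $\Int\tK$, starting at $z_0$, with the following properties. Their projections are simple loops, or simple arcs ending at the cone points of $K$. They meet only at $\pi(z_0)$ and contain no other cone points. Their union is a deformation retract of $K$, so its complement in $M$ has no relatively compact component. The end point $z_j$ of $c_j$ is either $g_jz_0$, or a fixed point whose stabilizer is generated by $g_j$. By van Kampen's theorem, the $g_j$ generate $\Gamma_K$. In the two cases, respectively,
$$\chi_{g_j}=\Phi(z_j)k_{g_j}(z_0)^{-1}\Phi(z_0)^{-1},\qquad\chi_{g_j}=\Phi(z_j)k_{g_j}(z_j)^{-1}\Phi(z_j)^{-1}.$$
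For given $\Phi(z_0)$, we call a value of $\Phi(z_j)$ \emph{good} if it makes $\chi_{g_j}$ unitary with $\tau(\chi_{g_j})=\rho(g_j)$.

\begin{stmt}{Lemma}
Good values exist. If $Z$ is good, so is every element of $\U_0Z$. A frame over $K$ is closed if and only if all its end values $\Phi(z_j)$ are good.
\end{stmt}
\Proof In the first case, good values exist because $\tau$ is onto. In the second, $k_{g_j}(z_j)^{-1}$ is unitary, and $\tau$ maps it to a rotation through the angle $\pm\arg g_j'(z_j)$. By (R) this rotation is conjugate to $\rho(g_j)$, so there is a good $Z\in\U$. The other claims are immediate from the formulas.\QED

We fix an exhaustion of $M$ by domains $K_n\subset\Int K_{n+1}$. It starts with a disk $K_0$ without cone points, and every step is of one of three kinds:
\begin{itemize}
\item $K_{n+1}$ retracts to $K_n$, with no new cone point;
\item $K_{n+1}$ retracts to the union of $K_n$ and an arc attached at both ends, with no new cone point;
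\item $K_{n+1}$ retracts to the union of $K_n$ and an arc leading to a single new cone point.
\end{itemize}
Such an exhaustion comes from a handle decomposition of $M$ with one $0$-handle and no $2$-handles. In the last two cases an arc system of $K_n$ extends to one of $K_{n+1}$ by one arc running over the attached arc. We have $\bigcup\tK_n=\D$ and $\bigcup\Gamma_{K_n}=\Gamma$.

\newsection\label{gauge}
In Chapter~\ref{ch4} we will need potentials which are normal only after a gauge transformation.

\begin{stmt}{Lemma}
Let $\Phi$ be a frame over $K$ with potential $\lambda^{-1}N(S)+O(\lambda^0)$, where $S$ is a holomorphic spinor, independent of $\lambda$ and without zeros. Then there is a normal frame over $K$ with the same $\chi_g$ and the same map $P\circ\Phi$. The line element of this map is $2\|S\|^2_\Phi|dz|$.
\end{stmt}
\Proof The function $S_2$ vanishes at all fixed points. Hence the weight zero functions $S_1$ and $S_2\omega_{-1}$ have no common zero. Near $K$ we can therefore solve $S_1t_2-S_2t_1=1$ with holomorphic $t_2$ of weight $0$ and $t_1$ of weight $-1$. The matrix $T=\mat{S_1}{t_1}{S_2}{t_2}$ satisfies $T\circ g=k_g^{-1}Tk_g$ and $T^{-1}N(S)T=\sigma_+$. Take the frame $\Phi T$ and use \eqref{trafo}.\QED

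\section{The closing conditions}\label{ch3}

The value $Z$ of a solution of $d\Phi=\Phi\xi\,dz$ at the end of an arc $c$ depends holomorphically on $\xi\in L^1(c,\fg)$, as Picard iteration shows. Its derivative in the direction $X$ is $\big(\int_c\Ad(\Phi)X\,dz\big)Z$.

\newsection\label{transv}
We first show that perturbations in $\fb$, which do not affect $E$, move $Z$ in all directions modulo $\U_0$.

\begin{stmt}{Lemma}
Let $\Phi$ be a nondegenerate normal frame on $V$, and let $c\subset V$ be an arc without fixed points. There are continuous functions $\varphi_1,\dots,\varphi_r$ on $c$, vanishing near its ends, such that the following real linear map is onto:
\begin{equation}\label{onto}
\fu_0\times\fb^r\to\fg,\qquad(Y,X_1,\dots,X_r)\mapsto Y+\sum_i\int_c\Ad(\Phi)\,\Omega(\varphi_iX_i)\,dz.
\end{equation}
\end{stmt}
\Proof Write $\Phi=Fb$. Let $W$ be the algebraic sum of the complex spaces $\Ad(\Phi(q))\fb=\Ad(F(q))\fb$, where $q$ runs over the interior of $c$. For any such $q$, the space $W+\fu_0$ contains $\Ad(F(q))(\fb_+\oplus\fu_0)$, which is closed and of codimension $6$. Therefore $W+\fu_0$ is closed, and it contains $\overline W$.

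For $X\in\fb$, the holomorphic map $z\mapsto\Ad(\Phi(z))X\in\fg/\overline W$ vanishes on $c$, hence on $V$. So $W+\fu_0$ contains $\Ad(F(z))\nu_0$ for every $z\in V$. This element of $\fu$ is mapped by $d\tau$ to the infinitesimal rotation about the normal line at $z$. By nondegeneracy, $W+\fu_0\supset\fu$, and so $W+\fu_0=\fg$.

Because the codimension above is finite, finitely many points $q_1,\dots,q_r$ suffice. Let $\varphi_i\,dz$ approximate the unit mass at $q_i$. Then \eqref{onto} approximates a surjective operator in norm, and surjectivity is an open condition.\QED

\newsection\label{period}
As a consequence, the closing conditions can be restored after any small change of the potential.

\begin{stmt}{Proposition}
Let $c_1,\dots,c_n$ be an arc system, and let $\Phi$ be a nondegenerate normal frame near $z_0$. Let $\xi_*$ be an integrable potential along the arcs which agrees with the potential of $\Phi$ on an initial piece of each arc. Let $Z_j$ be its end values for the initial value $\Phi(z_0)$. Suppose $\xi_l\to\xi_*$ in $L^1$ along the arcs. Then there are holomorphic maps $\eta_l:M\to\fb$, tending to $0$ locally uniformly, such that for large $l$ the end values of $\xi_l+\Omega(\eta_l)$ lie in $\U_0Z_j$.
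\end{stmt}
\Proof Apply Lemma~\ref{transv} on the initial piece of each $c_j$, and extend the resulting functions $\varphi_{ji}$ by zero to $\bigcup\pi(c_j)$. Approximate them there by holomorphic functions $\hat\varphi_{ji}$ on $M$. For $X=(X_{ji})$ with $X_{ji}\in\fb$, put $\eta_X=\sum\hat\varphi_{ji}X_{ji}$. Let $Z_j(\xi,X)$ be the end values of $\xi+\Omega(\eta_X)$, and consider the equations
$$\exp(-Y_j)\,Z_j(\xi,X)\,Z_j^{-1}=I,\qquad Y_j\in\fu_0,\quad j=1,\dots,n.$$
They hold at $\xi=\xi_*$, $X=0$, $Y=0$. The derivative with respect to $(X,Y)$ at this point is close to the direct sum of the maps \eqref{onto}, up to the sign of $Y$. So it is onto if the approximation is good enough. As a surjection of Hilbert spaces, it has a bounded right inverse. The implicit function theorem gives solutions $X(\xi)$, $Y(\xi)$ which tend to $0$ as $\xi\to\xi_*$.\QED

\newsection\label{steer}
To close a new handle we need large changes of the end value. At this point we use $E\not\equiv0$.

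\begin{stmt}{Lemma}
Let $\xi$ be a normal potential, and let $c:[0,1]\to\D$ be a smooth embedded arc on which $E\neq0$. Let $Z^0,Z^1\in\Lambda$, and let $\mathcal O$ be a neighbourhood of the identity in $\OAff$. There is a bounded measurable $X:c\to\fb$ such that the solution for $\xi+X$ with initial value $Z^0$ has end value $\kappa Z^1$, where $\kappa\in\U$ and $\tau(\kappa)\in\mathcal O$.
\end{stmt}
\Proof Let $Z^i=F^ib^i$ be the Iwasawa decompositions, let $\beta^i=(b^i_0)_{11}$, and put $p=-\frac12E(c)\dot c^2$. For $a,d\in\C$ and $\vartheta\in\R$ let
$$A(a,d,\vartheta)=\mat{i\vartheta}{\lambda^{-1}a-\bar d}{d-\lambda\bar a}{-i\vartheta}\in\fu.$$
The elements $d\tau(A)$ include all infinitesimal rotations about the origin and all translations orthogonal to $\nu_0$. Every proper motion is a finite product of such rotations and translations. So there are step functions $a^*,d^*,\vartheta$ on $[0,1]$ for which the solution of $F^{-1}\dot F=A(a^*,d^*,\vartheta)$, $F(0)=F^0$, satisfies $\tau(F(1))=\tau(F^1)$. Allowing an arbitrarily small error, we may assume that $a^*$ and $d^*$ never vanish.

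The roots $a_\pm$ of $a^2-2a^*a+pa^*/d^*=0$ are bounded and bounded away from zero. They satisfy
$$\tfrac12(a_++a_-)=a^*,\qquad\tfrac12(p/a_++p/a_-)=d^*.$$
Divide $[0,1]$ into short intervals. On each, freeze the roots, and let $a$ equal $a_+$ on one half and $a_-$ on the other. As the mesh tends to zero, $(a,p/a)$ stays bounded and tends weakly to $(a^*,d^*)$. Hence the solution of
$$F^{-1}\dot F=A(a,p/a,\vartheta),\qquad F(0)=F^0,$$
has $\tau(F(1))$ as close to $\tau(F^1)$ as we wish. This remains true after we change $a$ on a set of small measure, so that it becomes a smooth function without zeros with $a(i)=(\beta^i)^2\dot c(i)$ for $i=0,1$.

Let $\beta(t)$ be the continuous square root of $a/\dot c$ with $\beta(0)=\beta^0$. Then $\beta(1)=\pm\beta^1$. The group $\{b\in\B\mid(b_0)_{11}=1\}$ is connected. So there is a smooth path $b(t)$ in $\B$ from $b^0$ to $\pm b^1$ with $(b(t)_0)_{11}=\beta(t)$. By \eqref{conj}, $\Phi=Fb$ satisfies
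$$\Phi^{-1}\dot\Phi\equiv\lambda^{-1}\dot c\,\sigma_++(p/\dot c)\,\sigma_-\equiv\xi\dot c\pmod\fb.$$
This defines $X$. The end value is $\kappa Z^1$ with $\kappa=\pm F(1)(F^1)^{-1}$.\QED

\newsection\label{extend}
We collect the three approximation statements which drive the construction.

\begin{stmt}{Proposition}
\begin{description}
\item[a)] For every holomorphic $E\not\equiv0$ of weight $2$ on $\D$ there is a nondegenerate global normal frame with Hopf differential $E\,dz^2$.
\item[b)] Let $\Phi$ be a nondegenerate global normal frame which is closed over $K_n$ and has $E\not\equiv0$. Near $\tK_n$ it is a locally uniform limit of global normal frames with the same $E$ which are closed over $K_{n+1}$.
\item[c)] Let $\Phi$ be a nondegenerate normal frame which is closed over $K$. Let $E_l$ be holomorphic functions of weight $2$ on $\D$ which tend to $E$ over a neighbourhood of $K$. Near $\tK$, the frame $\Phi$ is a locally uniform limit of global normal frames, closed over $K$, with Hopf differentials $E_l\,dz^2$ ($l$ large).
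\end{description}
\end{stmt}
\Proof a) Choose six lines whose infinitesimal rotations are linearly independent, for instance the edges of a tetrahedron. Write them as $\tau(Z^i)(\R\nu_0)$ with $Z^i\in\U$. Take an arc which projects injectively and avoids the fixed points and the zeros of $E$. Start from \eqref{normal} with $\varphi=0$, and apply Lemma~\ref{steer} on six successive subarcs, with targets $Z^i$. Approximate the resulting $X$ in $L^1$ by $\Omega(\varphi)$, with $\varphi:M\to\fb$ holomorphic. The corresponding global frame has six normal lines close to the chosen ones.

b) If $\Gamma_{K_{n+1}}=\Gamma_{K_n}$, there is nothing to prove. Otherwise let $c$ be the new arc of the arc system, and let $Z$ be a good end value for it. Let $K^+$ be a slight thickening of $K_n$. Choose consecutive subarcs $c',c''$ of $c$ which project into $M\setminus K^+$ and contain neither fixed points nor zeros of $E$. Let $Z''$ be the value at the end of $c''$ which the potential $\xi$ of $\Phi$ transports to $Z$ along the rest of $c$.

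Adding $\sum\Omega(\varphi_iX_i)$ to $\xi$ on $c'$ multiplies the solution beyond $c'$ from the left by a constant loop $y$. By Lemma~\ref{transv} and the open mapping theorem, the cosets $\U_0y$ so obtained cover a neighbourhood $\mathcal W$ of $I$ in $\Lambda$. The set $\tau(\mathcal W\cap\U)$ is a neighbourhood of the identity. By Lemma~\ref{steer}, we can modify $\xi$ on $c''$ so that the value at its end becomes $\kappa Z''$, with $\kappa\in\U$ and $\tau(\kappa^{-1})\in\tau(\mathcal W\cap\U)$. Now choose the modification on $c'$ such that $y\in\U$ and $\tau(y)=\tau(\kappa^{-1})$. Then $y\kappa\in\U_0$, so the end value along $c$ is good.

Let $X$ be the total modification. It has values in $\fb$ and is supported in $c'\cup c''$. The complement of $K^+\cup\pi(c)$ has no relatively compact component. So there are holomorphic $\varphi_l:M\to\fb$ such that $\varphi_l\to0$ uniformly on $K^+$ and $\Omega(\varphi_l)\to X$ in $L^1(c)$. Apply Proposition~\ref{period} to $\xi_l=\xi+\Omega(\varphi_l)$. By Lemma~\ref{closed}, the corrected frames are closed over $K_{n+1}$.

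c) In \eqref{normal}, replace $E$ by $E_l$, and replace $\varphi$ by holomorphic maps on $M$ which converge to it near $K$. Then apply Proposition~\ref{period} and Lemma~\ref{closed}.\QED

\section{Complete surfaces}\label{ch4}

\newsection\label{caps}
We now attach a spherical cap to the surface at every boundary point. The unit vector $\nu(z)$ in the next lemma points from $\Psi(z)$ to the centre of the sphere. It need not be the normal of $\Psi$.

\begin{stmt}{Lemma}
Let $\Phi$ be a nondegenerate normal frame, closed over $K$, with immersion $\Psi$. Let $B\subset\Int\tK$ be compact, $0<\delta\le1$ and $\epsilon>0$. Let $\nu:\partial\tK\to S^2$ be continuous, with $\nu\circ g=d\rho(g)\nu$ for $g\in\Gamma_K$. Then there is a nondegenerate normal frame, closed over $K$, whose immersion $\hat\Psi$ has the following properties.
\begin{description}
\item[1.] $\|\hat\Psi-\Psi\|_{C^2(B)}<\epsilon$.
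\item[2.] There is a compact set $L$ with $\pi(B)\subset L\subset\Int K$, such that every path in $\tK$ whose projection joins $\pi(B)$ to $K\setminus L$ has $\hat\Psi$-length at least $\delta/4$.
\item[3.] For $z\in\tK$, either $|\hat\Psi(z)-\Psi(z)|<\epsilon$, or $|\hat\Psi(z)-\Psi(z^*)-y|<\epsilon$ for some $z^*\in\partial\tK$ and some $y$ with $|y-\nu(z^*)|=1$, $|y|\le2\delta$. If $z\in\partial\tK$, the second alternative holds with $z^*=z$ and $|y|=2\delta/\sqrt{1+\delta^2}$.
\end{description}
\end{stmt}
\Proof By Ahlfors' theorem \cite{Ah} there is a holomorphic function $f$ near $K$ with $|f|<1$ on $\Int K$, and with $|f|=1$ and $df\ne0$ on $\partial K$. We write $f'$ for the derivative of its lift, which has weight $1$.

\smallskip\emph{Step 1: the caps.} Let $z\in\partial\tK$ and $\Phi(z)=Fb$. Choose a unit vector $x\in\C^2$ with $\Ad(F(1))n(x)=\nu(z)$, and put
$$v^*=(\delta|f'|)^{1/2}b^{-1}x,\qquad Y^*=N(v^*)/f'.$$
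The vector valued loop $v^*$ is holomorphic in $|\lambda|<1$, and it is determined up to a unimodular constant. The Iwasawa factors of $\Phi(gz)=\chi_gFbk_g$ are $\chi_gFu$ and $u^{-1}bk_g$, where $u$ is diagonal, unitary and independent of $\lambda$. Hence $v^*$ obeys the transformation law of a spinor up to a unimodular constant. The possible choices thus form a principal circle bundle over $\partial K$. This bundle is trivial, so we can take $v^*$ to be a continuous spinor on $\partial\tK$.

For $\zeta\in\C$ we have
$$\Phi\,(I+\lambda^{-1}\zeta Y^*)=F\,(I+\lambda^{-1}\tilde\zeta N(x))\,b,\qquad|\tilde\zeta|=\delta|\zeta|.$$
By Lemma~\ref{loops} and \eqref{trafo}, for $|\zeta|\le1$,
\begin{equation}\label{ideal}
P\big(\Phi(I+\lambda^{-1}\zeta Y^*)\big)=\Psi+y,\qquad|y-\nu|=1,\qquad|y|=\frac{2\delta|\zeta|}{\sqrt{1+\delta^2|\zeta|^2}},
\end{equation}
and $\|v^*_0\|^2_{\Phi(I+\lambda^{-1}\zeta Y^*)}\ge\frac12\delta|f'|$.

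Approximate $v^*$ on $\partial K$ by a meromorphic spinor $v$, polynomial in $\lambda$, whose only pole lies over one zero of $f$. After adding a small multiple of $\omega_1$ to its second component, we may assume that the second component of $v_0$ has no zero on $\partial K$. Put $Y=N(v)/f'$.

Take $r<1$ so close to $1$ that the collar $A=\{r\le|f|\le1\}$ is disjoint from $\pi(B)$ and contains no cone point and no critical point of $f$. Let $\tilde A$ be its preimage in $\tK$. For $z\in\tilde A$, let $z^*\in\partial\tK$ be the end of the \emph{radial arc} $\arg f=\mbox{const}$ through $z$. If $v$ is close to $v^*$ and $r$ is close to $1$, then for all $z\in\tilde A$ and $|\zeta|\le1$,
\begin{equation}\label{near}
\begin{gathered}
\big|P\big(\Phi(I+\lambda^{-1}\zeta Y)\big)(z)-P\big(\Phi(I+\lambda^{-1}\zeta Y^*)\big)(z^*)\big|<\epsilon/2,\\
\|v_0\|^2_{\Phi(I+\lambda^{-1}\zeta Y)}>\tfrac25\delta|f'|.
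\end{gathered}
\end{equation}
Here and below the inequalities are invariant under $\Gamma_K$, so they need only be checked on a compact set.

\smallskip\emph{Step 2: the new frames.} For large $l$ put
$$s=\sqrt{2l+1}\,f^l,\qquad h=f^{2l+1},\qquad\xi_l=\xi+\lambda^{-1}\big(N(e_1+sv)-\sigma_+\big),$$
where $\xi$ is the potential of $\Phi$. Note that $h'=s^2f'$. The spinor $sv$ is holomorphic near $K$ and tends to $0$ locally uniformly on $\Int K$. So $\xi_l$ is an invariant potential, and its $\lambda^{-1}$-coefficient is $N(S)$ with $S=e_1+sv_0$. The zeros of $S_2$ on $K$ lie in a finite subset of $\Int K$ which does not depend on $l$, and there $S_1\to1$. Thus $S$ has no zeros for large $l$.

By Proposition~\ref{period} there are $\eta_l\to0$ such that the frame $\Phi_l$ with potential $\xi_l+\Omega(\eta_l)$ and $\Phi_l(z_0)=\Phi(z_0)$ is closed over $K$. We have $\Phi_l\to\Phi$ locally uniformly on $\Int\tK$. We will take $\hat\Psi=P\circ\Phi_l$ with $l$ large. By Lemma~\ref{gauge} it belongs to a closed normal frame. This frame is nondegenerate, 1.\ holds, and the first alternative of 3.\ holds off $\tilde A$.

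\smallskip\emph{Step 3: the collar.} On $\tilde A$ let $G=I+\lambda^{-1}hY$ and $\Theta=\Phi_lG^{-1}$. All $O$-terms below are uniform in $l$ on compact subsets of $\tilde A$. The loops $G^{\pm1}$ are bounded, since $|h|\le1$. From $Y^2=0$ we get
$$GYG^{-1}=Y,\qquad G'G^{-1}=\lambda^{-1}h'Y+O(|h|).$$
Also $\xi_l=\xi+\lambda^{-1}h'Y+O(|s|)$. The large terms $\lambda^{-1}h'Y$ therefore cancel in
$$\Theta^{-1}\Theta'=G\big(\xi_l+\Omega(\eta_l)\big)G^{-1}-G'G^{-1}=\xi+O\big(|s|+|h|+\|\eta_l\|\big).$$
The integral of $|s|+|h|$ over a radial arc is $O(l^{-1/2})$. On $|f|=r$ we have $\Theta\to\Phi$. Gronwall's inequality now gives $\Theta\to\Phi$ on $\tilde A$, that is,
\begin{equation}\label{RH}
\Phi_l-\Phi\,(I+\lambda^{-1}hY)\to0\quad\mbox{uniformly on compact subsets of }\tilde A.
\end{equation}
Together with \eqref{ideal} and \eqref{near}, this proves 3.

For large $l$, the band $\frac12\le|h|\le\frac78$ lies in $A$, and on it $|s|^2\ge l$. By \eqref{near} and \eqref{RH}, on this band
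$$\|S\|^2_{\Phi_l}=|s|^2\,\|v_0+e_1/s\|^2_{\Phi_l}\ge\tfrac13\delta|s|^2|f'|=\tfrac13\delta|h'|.$$
By Lemma~\ref{gauge}, the line element of $\hat\Psi$ is at least $\frac23\delta|dh|$ there. A path crossing the band has length at least $\frac23\cdot\frac38\,\delta=\delta/4$. So 2.\ holds with $L=\{p\in K\mid|h(p)|\le\frac78\}$.\QED

\newsection\label{generic}
Unwanted symmetries will be removed by means of the Hopf differential. Write $g^*E=(E\circ g)(g')^2$.

\begin{stmt}{Lemma}
Let $C\subset\Aut\D\setminus\Gamma$ be compact. The holomorphic functions $E$ of weight $2$ on $\D$ with $g^*E\neq E$ for all $g\in C$ are dense among all holomorphic functions of weight $2$.
\end{stmt}
\Proof Let $g_0\in C$. The equation $\pi(g_0z)=\pi(z)$ has only countably many solutions. So there are $z_1,z_2,z_3$ such that the six points $\pi(z_i)$, $\pi(g_0z_i)$ are distinct and are not cone points. By interpolation on $M$, there is a finite dimensional space $V$ of holomorphic functions of weight $2$ such that
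$$V\to\C^3,\qquad E\mapsto\big((g^*E-E)(z_i)\big)_{i=1,2,3}$$
is onto for $g=g_0$. It is then onto for all $g$ in a neighbourhood $O$ of $g_0$. Cover $C$ by finitely many such sets $O$, and replace $V$ by the sum of their spaces. For any $E^0$ and each $O$, the pairs $(g,E)\in O\times(E^0+V)$ with $(g^*E-E)(z_i)=0$ for $i=1,2,3$ form a submanifold of real codimension $6$. As $\dim_\R\Aut\D\le4$, its projection to $E^0+V$ has measure zero.\QED

\newsection\label{main}
We can now prove the main result.

\begin{stmt}{Theorem}
Let $\Gamma\subset\Aut\D$ act properly discontinuously with noncompact quotient, and let $\rho:\Gamma\to\OAff$ be a homomorphism. The following are equivalent.
\begin{description}
\item[1.] Condition {\rm(R)} holds.
\item[2.] Every $\Gamma$-invariant holomorphic quadratic differential $E\,dz^2\not\equiv0$ on $\D$ is the Hopf differential of an equivariant CMC-immersion $\Psi:\D\to\R^3$.
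\item[3.] There is a complete CMC-immersion $\Psi:\D\to\R^3$ with
$$\Aut_\Psi\D=\Gamma,\qquad\psi=\rho,\qquad\Aut\Psi(\D)=\rho(\Gamma).$$
\end{description}
If these hold, every $\Gamma$-invariant holomorphic quadratic differential is a locally uniform limit of Hopf differentials of immersions as in 3.
\end{stmt}
\Proof Each of 2.\ and 3.\ provides an equivariant immersion $\Psi$. If $g$ fixes $p$, then $\rho(g)$ fixes $\Psi(p)$ and rotates the tangent plane through the angle $\arg g'(p)$. This is (R).

For the converse implications, choose increasing compact sets $B_n\subset\tK_n$ with $\pi(B_n)=K_n$, such that every compact subset of $\D$ lies in some $B_n$. We construct nondegenerate global normal frames $\Phi_n$, closed over $K_n$, whose immersions satisfy $\|\Psi_{n+1}-\Psi_n\|_{C^2(B_n)}<\epsilon_n$. We choose $\epsilon_n$ after $\Psi_n$, and so small that the following holds: the $\epsilon_n$ are summable, and all changes after stage $n$ together alter the line element on $B_n$ by a factor between $\frac12$ and $2$. Then $\Psi_n$ converges in $C^2$ on compact sets to a CMC-immersion $\Psi$. Every $g\in\Gamma$ lies in $\Gamma_{K_n}$ for large $n$, so $\Psi$ is equivariant.

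\smallskip
1.$\Rightarrow$2. Take $\Phi_0$ from Proposition~\ref{extend}\,a). It is closed over $K_0$, since $\Gamma_{K_0}$ is trivial. Obtain $\Phi_{n+1}$ from $\Phi_n$ by part b). All $\Psi_n$ have the Hopf differential $E\,dz^2$, and so has $\Psi$.

\smallskip
1.$\Rightarrow$3. Fix a closed disk $\Delta\subset\tK_0$. Choose increasing compact sets $C_n$, possibly empty at first, with union $\Aut\D\setminus\Gamma$ and with $g(\Delta)\subset\pi^{-1}(K_n)$ for all $g\in C_n$. The condition
\begin{equation}\label{asym}
\min_{g\in C_n}\ \max_\Delta|g^*E-E|>0
\end{equation}
on functions of weight $2$ is stable under changes which are small on $B_n$.

Let $E\not\equiv0$ and $m$ be given, and construct $\Phi_0,\dots,\Phi_m$ as above. For $n\ge m$, pass from $\Phi_n$ to $\Phi_{n+1}$ in three steps.
\begin{itemize}
\item Close the frame over $K_{n+1}$ by Proposition~\ref{extend}\,b).
\item Apply Lemma~\ref{caps} with $K=K_{n+1}$, $B=B_n$, $\delta=1$, and $\nu$ the Gau\ss\ map.
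\item Approximate the result on $B_{n+1}$ by a global frame, using Proposition~\ref{extend}\,c). By Runge's theorem and Lemma~\ref{generic}, we can choose its Hopf differential to be nonzero and to satisfy \eqref{asym} for $C_{n+1}$.
\end{itemize}
We take the approximation in the third step and all later ones so close that, for the limit $\Psi$, condition \eqref{asym} persists and the line element on $B_{n+1}$ is at least half of that obtained in the second step. By equivariance, this bound holds on all of $\tK_{n+1}$. So every path in $\tK_{n+1}$ from $\tK_n$ to $\partial\tK_{n+1}$ has $\Psi$-length at least $\frac18$.

A divergent path in $\D$ which lies in no $\tK_n$ therefore has infinite length. So does a divergent path within some $\tK_n$, because $\Gamma_{K_n}$ acts on $\tK_n$ isometrically with compact quotient. Hence $\Psi$ is complete.

Every element of $\Aut_\Psi\D$ preserves the Hopf differential. By \eqref{asym}, $\Aut_\Psi\D=\Gamma$, and $\psi=\rho$ by equivariance.

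It remains to see that $\psi$ is onto. This is \cite[Theorem 2.10]{DH1}; we include the argument. Let $T\in\Aut\Psi(\D)$. The set $\Psi(\D)$ is a countable union of embedded closed disks. By Baire's theorem, $T\circ\Psi$ maps some open set into one of them. This gives a local isometry $g$ of $\D$ with $\Psi\circ g=T\circ\Psi$. It preserves the orientation, because $T$ is proper and preserves the nonzero mean curvature vector. Since $\D$ is complete, simply connected and real analytic, $g$ extends to a global isometry \cite[Section I.11]{He}. By analyticity, $\Psi\circ g=T\circ\Psi$ on $\D$.

Finally, the Hopf differential of $\Psi$ is as close to $E\,dz^2$ on $B_m$ as we wish. Since $m$ and $E\not\equiv0$ were arbitrary, the last assertion follows.\QED

\section{Applications}\label{ch5}

\newsection\label{surfaces}
Let $M$ be an open Riemann surface, let $\Gamma$ be the group of its universal covering, and let $\rho$ be trivial. Then (R) is void, and Theorem~\ref{main} gives the following.

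\begin{stmt}{Corollary}
Every open Riemann surface $M$ has a complete conformal CMC-immersion into $\R^3$ which does not factor through a nontrivial covering $M\to M'$. Every nonzero holomorphic quadratic differential on $M$ is the Hopf differential of a conformal CMC-immersion $M\to\R^3$.
\end{stmt}

Indeed, a factorization would make the kernel of $\psi$ larger than $\Gamma$. In the same way, by lifting to the universal cover, Theorem~\ref{main} applies to any group which acts effectively, holomorphically and properly discontinuously on a Riemann surface with noncompact quotient.

\newsection\label{groups}
Next we determine which symmetry groups occur.

\begin{stmt}{Corollary}
A subgroup $G\subset\OAff$ is the group $\Aut\Psi(\D)$ of a complete CMC-immersion with discrete $\Aut_\Psi\D$ if and only if $G$ is finite or countable.
\end{stmt}
\Proof Necessity follows from the surjectivity of $\psi$. For sufficiency, let $\Gamma$ uniformize $\C\setminus\mathbb Z$. This group is torsion free, and it is free on countably many generators. So there is a homomorphism $\rho$ of $\Gamma$ onto $G$, and Theorem~\ref{main} applies.\QED

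By \cite[Corollary 3.4]{DH1}, discreteness of $\Aut_\Psi\D$ excludes only the associated families of Delaunay surfaces. In \cite[Theorem 2.13]{DH1} the group $\Aut\Psi(\D)$ is shown to be closed for so-called admissible surfaces. The corollary shows that without this hypothesis it can even be a countable dense subgroup of $\OAff$.

\newsection\label{bordered}
So far we have used Lemma~\ref{caps} only to gain length. The freedom in the choice of $\nu$ also gives control of the position.

\begin{stmt}{Theorem}
Let $\Sigma$ be the interior of a compact connected Riemann surface with nonempty boundary.
\begin{description}
\item[1.] For every $R>0$ there is a complete conformal CMC-immersion of $\Sigma$ into the ball of radius $R$.
\item[2.] There is a proper conformal CMC-immersion $\Sigma\to\R^3$.
\end{description}
\end{stmt}
\Proof Attach collars, so that $\Sigma=\Int K$ for a domain $K$ in an open Riemann surface $M=\Gamma\backslash\D$. Let $\rho$ be trivial. By Proposition~\ref{extend}\,a) for the trivial group, there is a nondegenerate normal frame $\Phi^0$ on a small disk whose immersion satisfies $|P\circ\Phi^0|<R/2$. By \cite{GN} there is a holomorphic immersion $u:M\to\C$. After an affine change it maps $K$ into that disk. Then
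$$(\Phi^0\circ u)\,\diag\big((u')^{1/2},(u')^{-1/2}\big)$$
is a nondegenerate normal frame over $K$ with $\chi_g=\pm I$. Call its immersion $\Psi_1$.

We obtain $\Psi_{n+1}$ from $\Psi_n$ by Lemma~\ref{caps}, always on the same $K$, with rapidly decreasing $\epsilon_n$. The sets $B$ are chosen so that their projections $L_n'$ increase and exhaust $\Sigma$. Before each step we translate $\Psi_n$ slightly, so that it has no zero on $\partial K$. As in Section~\ref{main}, the limit $\Psi$ is a CMC-immersion of $\Sigma$. Note that $|y-\nu|=1$ means $\langle y,\nu\rangle=|y|^2/2$.

1. Take $\nu=-\Psi_n/|\Psi_n|$ and $\delta=\delta_0/n$. Then $\langle\Psi_n(z^*),y\rangle\le0$, so
$$|\Psi_n(z^*)+y|^2\le|\Psi_n(z^*)|^2+4\delta_0^2/n^2.$$
By part 3 of Lemma~\ref{caps}, $|\Psi|<R$ if $\delta_0$ and the $\epsilon_n$ are small. Choose $L'_{n+1}$ to contain in its interior the set $L$ from step $n$. In the limit, a path from $L'_n$ to the complement of $L_{n+1}'$ has length at least $\delta_0/8n$. Since $\sum1/n=\infty$, the immersion $\Psi$ is complete.

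2. Take $\nu=\Psi_n/|\Psi_n|$ and $\delta=1$, and let $m_n=\min_{\partial K}|\Psi_n|$. We have
$$|\Psi_n(z^*)+y|\ge|\Psi_n(z^*)|+|y|^2/2,$$
and $|y|^2=2$ at boundary points. Hence $m_{n+1}\ge m_n+\frac12$. Choose $L'_n$ so large that $|\Psi_n|>m_n-1$ on $K\setminus L'_n$. By part 3 of Lemma~\ref{caps}, $|\Psi_{n+1}|>m_n-1-\epsilon_n$ there. It follows that $|\Psi|>m_n-2$ on $L'_{n+1}\setminus L'_n$. So $\Psi$ is proper.\QED

\newsection\label{limits}
We close with the limits of these results. Noncompactness of the quotient cannot be dropped from Theorem~\ref{main}. Let $\Gamma$ be generated by $z\mapsto z+1$ and $z\mapsto e^{2\pi i/3}z$, and let $\rho$ be the standard extension of this action from $\C$ to $\R^3$. Then (R) holds. Every invariant holomorphic quadratic differential vanishes, so an equivariant CMC-immersion would map into a unit sphere. But no nontrivial translation preserves a sphere.

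Two questions remain open. First, we do not know whether 2.\ and 3.\ of Theorem~\ref{main} can be combined, so that a complete immersion has an exactly prescribed Hopf differential. The deformation of Section~\ref{caps} changes $E$ near the boundary, which is why we obtain only a dense set of differentials. Second, we do not know whether the proper immersions of Theorem~\ref{bordered} exist for every open Riemann surface.

\end{document}
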